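# Conformal welding of Gaussian multiplicative chaos measures with different parameters and arbitrary dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two Gaussian multiplicative chaos measures on the circle can be conformally welded, provided at least one is subcritical. The parameters may differ and the joint law is arbitrary. Almost surely, the welding exists and is unique for all relative rotations simultaneously. In particular, critical chaos can be welded to Lebesgue measure. The proof adapts the barrier argument that Ding and Gwynne used for the critical Liouville quantum gravity metric.

## 1. Introduction

Identify $\mathbb T=\mathbb R/\mathbb Z$ with the unit circle. Write $|\cdot|$ for Lebesgue measure and $d$ for the distance on $\mathbb T$, and put $\mathbb D^*=\hat{\mathbb C}\setminus\overline{\mathbb D}$.

A *length measure* $\nu$ is a finite atomless measure on $\mathbb T$ with full support. A *length parametrisation* of $\nu$ is an orientation-preserving homeomorphism $\phi$ of $\mathbb T$ with $|\phi(E)|=\nu(E)/\nu(\mathbb T)$. It is unique up to rotation. A *welding* of $\phi_1,\phi_2$ is a pair of conformal maps $f_1,f_2$, from $\mathbb D$ and $\mathbb D^*$ onto the two sides of a Jordan curve, such that
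$$f_1\circ\phi_1^{-1}=f_2\circ\phi_2^{-1}=:\eta\quad\text{on }\mathbb T.$$

Let $X$ be the Gaussian field on the circle with covariance $-\log|z-z'|$. By *$\gamma$-chaos* we mean the renormalised measure $e^{\gamma X}dx$, for $0\le\gamma\le\sqrt2$. The value $\sqrt2$ is critical.

**Previous results.**

- Astala, Jones, Kupiainen and Saksman [AJKS] welded subcritical chaos to Lebesgue measure. Their theorem does not cover critical chaos; see [Po, §4.2]. Tecu [T] treated a different measure, whose parameter tends to the critical value along the scales.
- Sheffield [She] welded independent quantum surfaces with the same subcritical parameter. Holden and Powell [HP] did so at criticality, and removability of that curve is proved in [KaMS]. These results rest on exact couplings with SLE.
- For two different nonzero parameters, the best results I know require independence and small parameters. Kupiainen, McAuley and Saksman [KuMS] assume $\gamma_1,\gamma_2\le\gamma_0$ for an unspecified small $\gamma_0$, and raise the extension to the whole subcritical range. Binder and Kojar [BK] assume $\gamma_1,\gamma_2<0.1818$.

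**Theorem 1.** *Let $\gamma_1,\gamma_2\in[0,\sqrt2]$, not both equal to $\sqrt2$. Let $\nu_i$ be a $\gamma_i$-chaos, with any joint law of $(\nu_1,\nu_2)$. Almost surely, every pair of length parametrisations of $\nu_1,\nu_2$ has a welding. The map $\eta$ is Hölder continuous, the curve is conformally removable, and the welding is unique up to a Möbius map.*

This removes both smallness and independence from [KuMS, BK], and it allows one critical side. The case $(\sqrt2,0)$ is the critical case of the problem of [AJKS]. Our method says nothing when both measures are critical.

**Method.** Ding and Gwynne [DG] control distances around every point of a critical field using two observations. First, local errors are essentially independent of the coarse field, so they should be estimated jointly with it rather than by a uniform bound. Second, a path that stays on one side of a barrier spends little time near it.

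We apply both observations along all branches of a tree of points at once, with the barriers supplied by masses of neighbouring arcs (Section 3). This gives a deterministic property of a single chaos measure, called tameness. It limits how many "necks" the measure has, that is, places where two points far apart in length are conformally close. Necks on the two sides can form chains, but tameness bounds the total size of these chains (Section 4). The resulting capacity estimate gives the welding (Section 5).

## 2. Tame measures

Let $\nu$ be a length measure. Dyadic arcs are half-open unless stated otherwise, and those of generation $n$ have length $2^{-n}$. A *gauge* is a function on dyadic arcs with $0<w(I)\le\nu(I)$. Put
$$w^+(I)=\inf_{x\in I}\ \sup\{w(J):x\in J\subset I\}.$$

For an integer $K\ge8$ and $0<\rho\le1$, let $\mathcal N_K(x,\rho)$ be the set of dyadic $I$ with $\rho/K\le|I|\le\rho$ and $d(x,I)\le K\rho$. Define
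$$\omega_K(x,\rho)=\min_{\mathcal N_K(x,\rho)}w,\qquad \omega_K^+(x,\rho)=\max_{\mathcal N_K(x,\rho)}w^+.$$
An arc $E$ with $|E|\ge4\rho/K$ and $d(x,E)\le(K-1)\rho$ contains a member of $\mathcal N_K(x,\rho)$. For such an arc,
$$\omega_K(x,\rho)\le\nu(E).\tag{2.1}$$

For an arc $B$ and $x\in B$, put
$$\mathcal U_B(x)=\frac1{\nu(B)}\int_B\log\frac{e|B|}{d(x,y)}\,\nu(dy),\qquad 
\mathcal I_K(B)=\sup\Big\{a:\nu\{x\in B:\mathcal U_B(x)\ge a\}\ge\frac{\nu(B)}K\Big\}.$$
Both are at least $1$.

Consider a partition of $\mathbb T$ into $m\ge2$ arcs $B_1,\dots,B_m$ in cyclic order. Let $e_k$ be the point where $B_k$ ends and $B_{k+1}$ begins, and set
$$\mu_k=\max\{\nu(B_k),\nu(B_{k+1})\},\qquad W_k=\sup_{\rho\le|B_k|+|B_{k+1}|}\omega_K(e_k,\rho).$$
By (2.1), $W_k\le\mu_k$. Define
$$\mathsf T=\sum_k\log\frac{\mu_k}{\nu(B_k)},\qquad 
\mathsf N_K=\sum_k\log\frac{\mu_k}{W_k},\qquad 
\mathsf P_K=\sum_k\log\mathcal I_K(B_k).$$
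Finally, let $\mathsf R_K$ be the $dr/r$-measure of the union of the intervals $[\omega_K(x,\rho),\omega_K^+(x,\rho)]$. The union is over all arcs $[x,x+\rho]\ne\mathbb T$ made of at least two consecutive $B_k$.

**Definition.** The measure $\nu$ is *$\theta$-tame* if it has a gauge such that, for every $K$ and $\varepsilon>0$, there is $C$ for which all partitions satisfy
$$\text{(T1) }\ \mathsf N_K\le\theta\,\mathsf T+Cm,\qquad 
\text{(T2) }\ \mathsf R_K\le\varepsilon\,\mathsf T+Cm,\qquad 
\text{(T3) }\ \mathsf P_K\le C(\mathsf T+m).$$

Tameness is preserved when $\nu$ is multiplied by a density with values in $[c,1/c]$. Indeed, with the gauge $cw$, the quantities $\mathsf T$ and $\mathsf N_K$ change by $O(m)$ and $\mathsf R_K$ is unchanged. The new $\mathcal I_K$ is at most $c^{-2}$ times the old $\mathcal I_{\lceil K/c^2\rceil}$.

**Theorem 2.** *If $\gamma<\sqrt2$, then $\gamma$-chaos is almost surely $\theta$-tame for some deterministic $\theta<1$. Critical chaos is almost surely $\theta$-tame for every $\theta>1$.*

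**Theorem 3.** *If $\nu_i$ is $\theta_i$-tame and $\theta_1+\theta_2<2$, then every pair of length parametrisations has a welding with $\eta$ Hölder continuous.*

*Proof of Theorem 1.* Tameness concerns one measure at a time, so Theorems 2 and 3 give existence under any coupling. If $\gamma_i<\sqrt2$, then $\phi_i$ is Hölder [AJKS, Theorem 3.7]. Hence $f_i=\eta\circ\phi_i$ is Hölder on the circle, and by the Hardy–Littlewood theorem it is Hölder on its closed disc. Jones and Smirnov [JS] proved that the boundary of such a domain is removable: a homeomorphism of the sphere that is conformal off it is Möbius. Two weldings differ by such a homeomorphism. ∎

## 3. Proof of Theorem 2

### 3.1 The field

Let $\kappa\ge0$ be smooth, even, positive definite and supported in $[-1/8,1/8]$, with $\kappa(0)=1$. Let $Z_j$, $j\ge0$, be independent smooth centred Gaussian fields on $\mathbb T$ with covariances $\int_1^2\kappa(2^ju\,d(x,y))\,du/u$. Thus $Z_j$ has variance $\log2$ and range of dependence $2^{-j}/8$. Put
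$$V_n(x)=\sum_{j<n}\big[(1+\gamma^2/2)\log2-\gamma Z_j(x)\big],\qquad 
\nu=\lim_{n\to\infty}a_n2^ne^{-V_n}dx,\qquad \nu_n=e^{V_n}\nu.$$
Here $a_n=1$ if $\gamma<\sqrt2$, and $a_n=\sqrt n$ if $\gamma=\sqrt2$. We use these standard facts [RV, DRSV, Sha, JuS, Po].

- **(F1)** The limit exists in probability and is a length measure. For every arc $I$ and every real $q<2/\gamma^2$, we have $\mathbb E\,\nu(I)^q<\infty$.
- **(F2)** The restriction $\nu_n|_I$ is determined by $(Z_j|_I)_{j\ge n}$. If $|I|\le2^{-n-1}$, its image under dilation by $2^n$ has the law of $\nu$ on an arc of length $2^n|I|$.
- **(F3)** Mollifying $\sum_jZ_j$ gives the same chaos, up to a constant factor.

The covariance of $\sum_jZ_j$ has Fourier coefficients $|k|^{-1}\int_0^{|k|}\hat\kappa$. These differ from the coefficients $1/(2|k|)$ for $X$ by a rapidly decreasing sequence. Using the same Gaussian variables in both Fourier series makes the difference of the fields smooth. By (F3), the two chaos measures then differ by a positive continuous density. So it suffices to treat $\nu$.

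We use the usual change of measure along spines. Call a finite set $\mathcal R$ of pairs $(x,j)$ *separated* if distinct pairs $(x,j),(x',j)$ satisfy $d(x,x')\ge2^{-j}$. Set
$$\Sigma=\sum_{(x,j)\in\mathcal R}\big(V_{j+1}(x)-V_j(x)\big),\qquad d\mathbb P^{\mathcal R}=2^{|\mathcal R|}e^{-\Sigma}\,d\mathbb P.$$
By the Cameron–Martin formula, $\mathbb P^{\mathcal R}$ is a probability measure that shifts each $Z_j$ by a deterministic function. The shift is $O(1)$, has derivative $O(2^j)$, and is supported within $2^{-j}/8$ of the points $x$ with $(x,j)\in\mathcal R$. Under $\mathbb P^{\mathcal R}$, the summands of $\Sigma$ are independent Gaussians with mean $(1-\gamma^2/2)\log2$ and variance $\gamma^2\log2$.

### 3.2 Three estimates

The first lemma is our form of the principle that a path is rarely near its barrier. What matters is that the bound is summable in $L$.

**Lemma 4.** *Let $S$ be a random walk from $0$ with the increments just described. Put $u=-\min_{j\le L}S_j$ and $v=S_L+2u$, and let $\varepsilon>0$.*

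1. *If $\gamma=\sqrt2$, then $\mathbb Ee^{-\varepsilon v}\le C(1+L)^{-7/5}$.*
2. *If $\gamma<\sqrt2$, there is $\delta_0(\gamma)>0$ such that $\mathbb Ee^{\delta_0u-\varepsilon v}$ decays exponentially in $L$.*

*Proof.* For (1), embed $S$ in a Brownian motion $B$. By Pitman's theorem [Pi], $\hat v=B_L-2\min_{[0,L]}B$ is distributed as the modulus of a three-dimensional Gaussian with variance of order $L$. Hence $\mathbb Ee^{-\varepsilon\hat v}\le C(1+L)^{-3/2}$. Also $v\ge\hat v-2\Delta$, where $\Delta$ is the largest oscillation of $B$ on an interval $[j,j+1]\subset[0,L]$. We have $\mathbb Ee^{A\Delta}\le C_A(1+L)$ for all $A$. Apply Hölder's inequality with the exponent on $e^{-\varepsilon\hat v}$ close to $1$.

In (2) the drift is positive, so $u$ has an exponential moment bounded in $L$. Since $v\ge\max(S_L,0)$, Cauchy–Schwarz gives the claim. ∎

For a dyadic arc $I$ of generation $n$, let $V(I)$ be the value of $V_n$ at its centre. Define
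$$o(I)=\max_{j\in\{n,n+1\}}\sup_{\bar I}|V_j-V(I)|,$$
$$\xi(I)=1+o(I)+\log_+\frac{e^{-V(I)}}{\nu(I)}+\inf_{x\in I}\sup_{j\ge n}\big(V(I)-V_j(x)\big)_+.$$
Our gauge is $w(I)=\min\{\nu(I),\inf_Ie^{-V_n}\}$. It satisfies
$$e^{-V(I)-\xi(I)}\le w(I)\le w^+(I)\le e^{-V(I)+\xi(I)}.\tag{3.1}$$

**Lemma 5.** *For every $A>0$ there is $C_A$ with the following property. If $\mathcal R$ is separated and involves at most $m$ points, and $\mathcal B$ is a finite set of dyadic arcs, then*
$$\mathbb E^{\mathcal R}\exp\Big(A\sum_{I\in\mathcal B}\xi(I)\Big)\le C_A^{|\mathcal B|+m}.$$

*Proof.* We first treat $o$. For $J$ of generation $j$, let $h_J=1+\sup_J(|Z_j|+2^{-j}|Z_j'|)$. Then
$$\sum_{I\in\mathcal B}o(I)\le C\sum_Jc_Jh_J,\qquad c_J=\sum_{I\in\mathcal B,\ I\subset J}\frac{|I|}{|J|}.$$
Clearly $\sum_Jc_J\le2|\mathcal B|$. The part of $c_J$ coming from arcs $i$ generations below $J$ is at most $1$, and its sum over $J$ is at most $2^{-i}|\mathcal B|$. Minkowski's inequality therefore gives $\sum_Jc_J^2\le C|\mathcal B|$.

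Under $\mathbb P^{\mathcal R}$ the $h_J$ have uniformly Gaussian tails. They split into two families of independent variables, according to the parity of $J$ within its generation. Cauchy–Schwarz now gives the bound for $o$.

For the other terms, let $\mathcal T$ be the tree of dyadic arcs containing a member of $\mathcal B$ or one of the $m$ points. At most $|\mathcal B|+m$ vertices have both children in $\mathcal T$. From each $I\in\mathcal B$, walk downwards as follows. If the current vertex has a child outside $\mathcal T$, stop and call such a child $I^*$. Otherwise move to the left child on the first step and to the right child on later steps.

Each vertex lies on at most two walks, so the walks have total length $O(|\mathcal B|+m)$. Distinct arcs $I^*$ are disjoint, contain none of the $m$ points, and are each used at most twice.

Let $I^*$ have generation $n^*$ and middle half $I^\circ$. Then
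$$\xi(I)\le1+5\sum_{J\text{ on the walk}}o(J)+\log_+\frac1{\nu_{n^*}(I^\circ)}+\inf_{x\in I^\circ}\sup_{j\ge n^*}\big(V_{n^*}(x)-V_j(x)\big).$$
The sum of the last two terms is unaffected by the change of measure. It has a fixed law and is independent for distinct $I^*$. By Cauchy–Schwarz, it remains to show that both terms have all exponential moments.

For the first term this is (F1). For the second, $e^{-V_j(x)}$ is a supermartingale, so for fixed $x$ the supremum exceeds $a$ with probability at most $e^{-a}$. Take $q$ equally spaced points of $I^\circ$. Their walks are independent after $O(\log q)$ steps. So the infimum is at most the maximum of finitely many Gaussians plus a variable with tail $e^{-qa}$. Since $q$ is arbitrary, the proof is complete. ∎

Fix $K$ and a sufficiently large constant $\Lambda=\Lambda(K)$. Let $\xi^*(x,n)$ be the sum of $\xi(I)$ over dyadic $I$ with $\Lambda^{-1}\le2^n|I|\le\Lambda$ and $2^nd(x,I)\le\Lambda$. For a dyadic arc, $\xi^*(I)$ denotes this quantity at its centre and generation.

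If $I,J$ are neighbours in one generation, or parent and child, then $|V(I)-V(J)|\le o(I)+o(J)$. With (3.1), this gives:

> **(L)** If $d(x,y)\le10\cdot2^{-n}$ and $2^{-n-1}\le\rho\le2^{-n}$, then each of $V_n(y)$, $V_{n+1}(y)$, $-\log\omega_K(y,\rho)$ and $-\log\omega^+_K(y,\rho)$ is within $C\xi^*(x,n)$ of $V_n(x)$.

Lemma 5 applies to any sum $\sum_i\xi^*(x_i,n_i)$ of *bounded multiplicity*. This means that each dyadic arc of generation $n$ contains boundedly many $x_i$ with $n_i=n$.

**Lemma 6.** *Let $p(x)=\int\log\frac1{d(x,y)}\,\nu(dy)$. Then $Q=1+\int p^{1/4}\,d\nu$ has a finite moment of some positive order.*

*Proof.* Write $I\sim I'$ if these arcs have the same generation and are at distance $|I|$ or $2|I|$. Classify pairs $(x,y)$ by the first generation at which their dyadic arcs are neither equal nor adjacent. This gives
$$Q\le1+C\sum_{n\ge2}n^{1/4}\sum_{I\sim I',\ |I|=2^{-n}}\nu(I)\nu(I')^{1/4}.$$

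Let $x$ be the centre of $I$. Put $M=\max(1,\nu(\mathbb T))$ and $\bar\xi=\max_{j\le n}\xi^*(x,j)$. Let $u,v$ be the quantities of Lemma 4 for $(V_j(x))_{j\le n}$. Since $w\le M$, (L) gives the barrier $u\le\log M+C\bar\xi$. Using $\nu(I)\le M^{1/8}\nu(I)^{7/8}$ and $V_n(x)=v-2u$, we obtain
$$M^{-3/8}\nu(I)\nu(I')^{1/4}\le e^{-V_n(x)}\,e^{-v/8}\,\nu_n(I)^{7/8}\nu_n(I')^{1/4}\,e^{C\bar\xi}.$$

Take $\mathcal R=\{(x,j):j<n\}$. Under $\mathbb P^{\mathcal R}$ the variables $v$, $\nu_n(I)$ and $\nu_n(I')$ are independent, and the last two keep their original laws. By Lemma 5, $\mathbb E^{\mathcal R}e^{A\bar\xi}\le C_An$. Lemma 4, (F1) and Hölder's inequality with exponent close to $1$ bound the $\mathbb P$-expectation of the right side by $C2^{-n}n^{-4/3}$.

Since $\sum n^{1/4-4/3}<\infty$, we get $\mathbb E[M^{-3/8}Q]<\infty$. As $M$ has a positive moment, so does $Q$. ∎

### 3.3 A sum over configurations

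Let $x_1,\dots,x_m$ be distinct points in cyclic order, with $m\ge2$ and gaps $G_k=[x_k,x_{k+1}]$. Define $n_k$ by $2^{-n_k}\le|G_k|<2^{1-n_k}$, and put $s_k=\max(n_{k-1},n_k)$. Let $I_k\ni x_k$ be the dyadic arc of generation $s_k+5$.

The *type* of the configuration is $((n_k),(I_k))$. Fix a deterministic representative of each type. The following definitions refer to it.

**Clusters.** Order the indices lexicographically by $(n_k,k)$, and let $k_0$ be the least. Note that $2^{n_{k_0}}\le2m$.

For $k\ne k_0$, let $k^-$ and $k^+$ be the nearest indices on the left and right that precede $k$ in this order. Let $k^*$ be the later of the two in this order. The map $k\mapsto k^*$ is the parent map of a binary tree. Put
$$\mathcal C_k=\bigcup_iG_i,\qquad \lambda_k=\sum_i2^{-n_i},$$
where $i$ runs strictly between $k^-$ and $k^+$. Then $\lambda_k\le|\mathcal C_k|<2\lambda_k$. Let $z_k$ be the left endpoint of $\mathcal C_k$.

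The cluster $k$ is *alive* at the integer times $j\in[n_{k^*},n_k)$. For $j\ge n_{k_0}$, the clusters alive at $j$ are exactly the maximal runs of gaps with $n_i>j$. They are therefore at least $2^{-j}$ apart. It also follows that:

> **(D)** If $x_i$ is an endpoint of $G_k$, then $[n_k,s_i)$ is the disjoint union of the lifetimes of the clusters adjacent to $G_k$ at $x_i$. Each cluster appears at most twice in these decompositions.

An alive pair $(k,j)$ is *narrow* if $\lambda_k\le2^{-j}$, and *wide* otherwise. The narrow times form an initial interval $[n_{k^*},\tau_k)$ of the lifetime. Let $L_k\ge0$ be its length, and put $\mathcal L=\sum_{k\ne k_0}\log(1+L_k)$. We have
$$\sum_{(k,j)\text{ wide}}2^j\lambda_k\le\sum_i\sum_{j<n_i}2^{j-n_i}\le m.\tag{3.2}$$
In particular, there are at most $m$ wide pairs.

The sequence $(n_k)$ is determined by $k_0$, $n_{k_0}$, the tree, the numbers of wide times, and the $L_k$. All these data except the $L_k$ have at most $C^m$ possible values. Hence
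$$\sum_{(n_k)}e^{-b\mathcal L}\le C_b^m\qquad(b>1).\tag{3.3}$$

**Spines.** Let $\mathcal R=\{(x_k,j):n_{k-1}\le j<s_k\}$. This set is separated, because each point present at time $j$ has a gap of length at least $2^{-j}$ on its left. Here
$$\Sigma=\sum_k\big(V_{s_k}(x_k)-V_{n_{k-1}}(x_k)\big).$$

There are at most $C^m2^{|\mathcal R|}$ types with a given $(n_k)$. To see this, choose the $I_k$ successively, starting at $k_0+1$. There are at most $C2^{s_k-n_{k-1}}$ choices for each, with an extra factor $m$ for the first.

For $k\ne k_0$, let $u_k,v_k$ be the quantities of Lemma 4 for the walk
$$V_j(z_k)-V_{n_{k^*}}(z_k),\qquad n_{k^*}\le j\le\tau_k.$$
These walks use disjoint parts of $\mathcal R$. For every $k$, put
$$Y_k=\nu_{s_k}(I_k),\qquad p_k(x)=\int_{3I_k}\log\frac{2^{-s_k}}{d(x,y)}\,\nu_{s_k}(dy),\qquad Q_k=1+\int_{I_k}p_k^{1/4}\,d\nu_{s_k},$$
where $3I_k$ is the concentric arc of triple length.

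Every other point of the configuration is at least $2^{-s_k}$ from $x_k$. So under $\mathbb P^{\mathcal R}$, all the pairs $(Y_k,Q_k)$ and $(u_k,v_k)$ are independent, and the pairs $(Y_k,Q_k)$ keep their original laws. By (F2), $Y_k$ and $Q_k$ are stochastically dominated by $\nu(\mathbb T)$ and $Q$.

**Errors.** Call a dyadic arc *busy* if its generation is at most $n_{k_0}$, or if it has generation $j$ and meets $\mathcal C_k$ for a wide pair $(k,j)$. By (3.2) there are $O(m)$ busy arcs. Put
$$\mathrm{Err}=\sum_k\xi^*(x_{k+1},n_k)+\sum_{I\text{ busy}}\xi^*(I)+\sum_{k:\,L_k\ge1}\ \max_{n_{k^*}\le j\le\tau_k}\xi^*(z_k,j).$$
Then $\mathrm{Err}\ge m$. There are $e^{\mathcal L}$ ways to choose the times in the maxima, and each choice gives a sum of bounded multiplicity. By Lemma 5,
$$\mathbb E^{\mathcal R}e^{A\,\mathrm{Err}}\le C_A^m\,e^{\mathcal L}\qquad\text{for every }A>0.\tag{3.4}$$

Set $\delta=0$ if $\gamma=\sqrt2$. Otherwise fix $0<\delta\le\min(1,\delta_0/2)$ with $1+\delta<2/\gamma^2$.

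**Lemma 7.** *For $0<\varepsilon<1/10$ there is $\beta\in(0,1)$ with the following property. For $A>0$, define for each type*
$$\Psi=-\Sigma+\sum_k\big[(1+\delta-\varepsilon)\log(1+Y_k)+\beta\log Q_k\big]+\sum_{k\ne k_0}(\delta u_k-\varepsilon v_k)+(2\delta+\beta)\mathcal L+A\,\mathrm{Err}.$$
*Almost surely there is $C'<\infty$ such that, for all $m$, the sum of $e^\Psi$ over types with $m$ points is at most $e^{C'm}$.*

*Proof.* We have $\mathbb Ee^\Psi=2^{-|\mathcal R|}\mathbb E^{\mathcal R}e^{\Psi+\Sigma}$. Apply Hölder's inequality, with exponent $q$ on the product of the independent factors and the conjugate exponent on $e^{A\,\mathrm{Err}}$. Choose $q>1$ close to $1$, and then $\beta$ small.

By (F1) and Lemma 6, each factor involving $(Y_k,Q_k)$ has bounded $L^q$ norm. By (3.4), the error factor contributes at most $C^me^{(1-1/q)\mathcal L}$. By Lemma 4, each walk contributes at most $C(1+L_k)^{-7/(5q)}$ in the critical case, and a factor exponentially small in $L_k$ otherwise. In both cases,
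$$\mathbb Ee^\Psi\le C^m2^{-|\mathcal R|}e^{-5\mathcal L/4}.$$
By the count of types and (3.3), the sum over types has expectation at most $C^m$. Markov's inequality and the Borel–Cantelli lemma finish the proof. ∎

### 3.4 From configurations to partitions

Work on the event that Lemma 7 holds for all integers $K,A$ and all rational $\varepsilon$. Below, $C$ is deterministic and independent of $A$, while $C'$ may be random and may depend on $A$. Neither depends on the partition.

**Choosing a type.** Fix a partition $(B_k)$. Put $B_k'=\{x\in B_k:\mathcal U_{B_k}(x)\ge\mathcal I_K(B_k)\}$, so that $\nu(B_k')\ge\nu(B_k)/K$. For a type, let
$$\pi_k=\log\frac{\nu(B_k)}{\nu(I_k\cap B_k')}\ge0,\qquad \Pi=\sum_k\pi_k.$$

The product of the measures $\nu|_{B_k'}/\nu(B_k)$ has total mass at least $K^{-m}$, and it gives each type mass at most $e^{-\Pi}$. For given $(n_k)$, at most $C^m$ types have positive mass, because $I_k$ must be within $2^{1-s_k}$ of $e_{k-1}$ or $e_k$.

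By (3.3), if $C$ is large, the types with $\Pi>2\mathcal L+Cm$ have total mass at most $K^{-m}/2$. So $\sum e^{-\Pi}\ge K^{-m}/2$ over the remaining types of positive mass. Comparing with Lemma 7, one of them satisfies
$$\Pi\le2\mathcal L+Cm,\qquad \Psi+\Pi\le C'm.\tag{3.5}$$

Fix this type, and a configuration $(x_k')\in\prod B_k'$ that has it. Its gaps satisfy $e_k\in G_k'\subset B_k\cup B_{k+1}$, and $d(x_k,x_k')\le2^{-s_k-5}$. Define
$$y_k=V_{n_k}(x_{k+1})+\log\mu_k,\qquad y=\sum_ky_k,\qquad \zeta_k=V_{s_k}(x_k)+\log\nu(I_k\cap B_k').$$
Substitution gives the identity
$$\sum_k\zeta_k-\Sigma+\Pi=y-\mathsf T.\tag{3.6}$$

We now prove five inequalities. Superscripts $\pm$ on $y_k,\zeta_k$ denote positive and negative parts. The symbol "err" denotes nonnegative terms whose sum over $k$ is at most $C\,\mathrm{Err}$. They all come from (L).

**(a)** *Both $\mathsf N_K$ and $\sum y_k^+$ are at most $y+C\,\mathrm{Err}$.*

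Since $2^{-n_k}\le|B_k|+|B_{k+1}|$, we have $W_k\ge\omega_K(e_k,2^{-n_k})$. Thus $0\le\log(\mu_k/W_k)\le y_k+\mathrm{err}$, which gives both claims.

**(b)** $\sum\zeta_k^++\sum v_k\le5y+\mathsf T+C\,\mathrm{Err}$.

If $i\in\{k-1,k\}$ has $n_i=s_k$, then $\zeta_k\le y_i+\mathrm{err}$. Hence $\sum\zeta_k^+\le2y+C\,\mathrm{Err}$.

Suppose $L_k\ge1$, and put $\bar\mu_k=\min(\mu_{k^-},\mu_{k^+})$. For $n_{k^*}\le j\le\tau_k$, each gap $G'_{k^\pm}$ has length at least $2^{-j}$, has mass at most $2\mu_{k^\pm}$, and comes within $5\cdot2^{-j}$ of $z_k$. By (2.1) and (L), we obtain the barrier
$$V_j(z_k)\ge-\log\bar\mu_k-\mathrm{err}.$$
At the two ends of the walk,
$$V_{n_{k^*}}(z_k)\le y_{k^*}-\log\bar\mu_k+\mathrm{err},\qquad V_{\tau_k}(z_k)\le y_k-\log\mu_k+\mathrm{err}.$$
For the second bound, move from $z_k$ to $x_{k+1}$ at time $\tau_k$, and then pass through the busy arcs containing $x_{k+1}$ until time $n_k$. Therefore
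$$v_k\le y_{k^*}^++y_k^++\log_+(\bar\mu_k/\mu_k)+\mathrm{err}.$$

If $\mu_k<r\le\bar\mu_k$, the maximal run of indices $i$ with $\mu_i<r$ that contains $k$ lies strictly between $k^-$ and $k^+$. So $k$ is the least element of this run in our order, and each run contains at most one such $k$. Integrating against $dr/r$,
$$\sum_{k\ne k_0}\log_+\frac{\bar\mu_k}{\mu_k}\le\sum_k\log_+\frac{\mu_{k-1}}{\mu_k}\le\sum_k\log\frac{\mu_{k-1}}{\nu(B_k)}=\mathsf T.$$
Each index has at most two children, so (b) follows from (a).

**(c)** $y\le2\big(\Pi+\sum\zeta_k^++\sum u_k\big)+C\,\mathrm{Err}$.

Choose $i\in\{k,k+1\}$ with $\mu_k=\nu(B_i)$. Then
$$y_k\le\pi_i+\zeta_i+V_{n_k}(x_i)-V_{s_i}(x_i)+\mathrm{err}.$$
Split the difference into lifetimes using (D). During the narrow times of a cluster $k'$, the walk at $x_i$ decreases by at most $u_{k'}+\mathrm{err}$. Each wide time costs the error of one busy arc. Summing gives (c).

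**(d)** $\mathsf P_K\le2\mathcal L+4\sum\log Q_k+5\sum\zeta_k^-+C\,\mathrm{Err}$.

We have $B_k\subset G'_{k-1}\cup G_k'$. Splitting the integral at the boundary of $3I_k$, we get for $x\in I_k\cap B_k'$
$$\mathcal I_K(B_k)\le\mathcal U_{B_k}(x)\le C+|n_k-n_{k-1}|+e^{-\zeta_k+\mathrm{err}}\,p_k(x).$$
Some such $x$ satisfies
$$p_k(x)^{1/4}\le\frac{Q_k}{\nu_{s_k}(I_k\cap B_k')}\le Q_ke^{-\zeta_k+\mathrm{err}}.$$
By (D) and (3.2), $\sum\log(1+|n_k-n_{k-1}|)\le2\mathcal L+2m$. This gives (d).

**(e)** $\mathsf R_K\le C\,\mathrm{Err}$.

Let $E=[x,x+\rho]$ be an arc in the definition of $\mathsf R_K$, with $2^{-j-1}\le\rho<2^{-j}$. It contains some gap $G_i'$, and every gap it contains has $n_i>j$.

Suppose first that the generation-$j$ arc $I$ containing $x_i$ is busy. By (L), the interval attached to $E$ lies in $[e^{-V(I)-C\xi^*(I)},e^{-V(I)+C\xi^*(I)}]$.

Otherwise all gaps in $E$ belong to one cluster $k$, and $(k,j)$ is narrow. The same inclusion then holds with $V_j(z_k)$ and $\xi^*(z_k,j)$. Only boundedly many $j$ arise for each $k$. Indeed, each endpoint of $E$ either lies in the cluster formed from the points $x'$, or is $e_{k^-}$ or $e_{k^+}$. So $\rho\in[\alpha,\alpha+2\lambda_k]$ for one of four numbers $\alpha\ge0$ depending only on $k$. Narrowness gives $\rho\ge\lambda_k/2$, so each $\alpha$ determines $\rho$ up to a factor $5$.

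Summing the logarithmic lengths of these intervals proves (e).

**Conclusion.** We have $\log(1+Y_k)\ge\zeta_k^+-\mathrm{err}$. By (3.6),
$$\begin{aligned}\Psi+\Pi\ \ge\ &y-\mathsf T+\sum\zeta_k^-+\delta\Big(\sum\zeta_k^++\sum u_k+2\mathcal L\Big)-\varepsilon\Big(\sum\zeta_k^++\sum v_k\Big)\\&+\beta\Big(\sum\log Q_k+\mathcal L\Big)+(A-C)\,\mathrm{Err}.\end{aligned}$$
Now (3.5) and (a)–(d) give
$$(1+\delta/2-5\varepsilon)\,\mathsf N_K+\frac\beta5\,\mathsf P_K+(A-C)\,\mathrm{Err}\le(1+\varepsilon)\,\mathsf T+C'm.$$
Since $A$ is arbitrary, this and (e) prove (T1)–(T3) with
$$\theta=\frac{1+\varepsilon}{1+\delta/2-5\varepsilon}.$$
Taking $\varepsilon$ small proves Theorem 2. ∎

## 4. A capacity estimate

The rest of the paper is deterministic. Let $\nu_1,\nu_2$ be as in Theorem 3, normalised to have mass one, and put $\theta=\theta_1+\theta_2<2$. Fix $\phi_1,\phi_2$. We call their common target the *length circle*, and the domain of $\phi_i$ *side $i$*. A partition of the length circle pulls back to both sides, with the same $m$ and $\mathsf T$.

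### 4.1 Closing a point under necks

Fix an integer $H\ge8$. Two points $x,x'$ on one side are *$r$-linked* if
$$\omega_H(x,\rho)\le r\ \text{ and }\ \omega_H(x',\rho)\le r\qquad\text{for all }0<\rho\le d(x,x').$$
We use the same term for their images on the length circle. By (2.1), points of the length circle at distance at most $r$ are $r$-linked on both sides.

Suppose consecutive points of $x_0,\dots,x_q$ are $r$-linked on one side, and $K\ge16Hq$. Then
$$\omega_K(x_0,\rho)\le r\qquad\text{for }0<\rho\le\min\{1,8d(x_0,x_q)\}.\tag{4.1}$$
Indeed, take the first $j$ with $d(x_j,x_{j+1})\ge\rho/(8q)$. Then $d(x_0,x_j)\le\rho$, so $\mathcal N_H(x_j,\rho/(8q))\subset\mathcal N_K(x_0,\rho)$.

**Lemma 8.** *There is an integer $C_0$, depending only on $\theta$, with the following property. For every $H$ there are $M\ge8$ and $n_0$ such that, for all $t_0$ in the length circle and $n\ge n_0$, there are finite sets $t_0\in S_n\subset\dots\subset S_0$ satisfying:*

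1. *Every point that is $2^{-\ell}$-linked on either side to a point of $S_\ell$ is at distance less than $M2^{-\ell}$ from $S_\ell$.*
2. *If $F_\ell$ is the closed $2^{-\ell}$-neighbourhood of $S_\ell$ and $\alpha_\ell=2^\ell|F_\ell|$, then $\sum_{\ell=0}^n\alpha_\ell\le C_0n$.*

*Proof.* **Construction.** Start with $t_0$ and $r_0=2^{-n}$. For $\ell=n,n-1,\dots,0$, repeatedly add a point that violates (1) for the current set. When none is left, call the current set $S_\ell$. This terminates because the points are $2^{-n}$-separated.

Let $t_1,\dots,t_m$ be the added points. Put $r_j=2^{-\ell}$ if $t_j$ was added at stage $\ell$. Record an earlier point to which $t_j$ was linked, and the side of that link. Set
$$d_j=d(t_j,\{t_0,\dots,t_{j-1}\}),\qquad \Delta_j=\log(d_j/r_j)\ge\log M.$$
Let $A_i$ be the sum of the $\Delta_j$ over links on side $i$, and let $A=A_1+A_2$. Then $m\le A/\log M$.

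Adding the intervals around the $t_j$ one at a time gives
$$\alpha_\ell\le2+\sum_{j\ge1:\ r_j\le2^{-\ell}}\min(2,2^\ell d_j).$$
Hence $\sum\alpha_\ell\le2(n+1)+5A$. It remains to bound $A$.

**A partition.** Call the arcs between consecutive points of $S_0$ *spacings*. Partition the length circle into the balls $[t_j-r_j,t_j+r_j]$ and the gaps between them. Since $M\ge8$, each gap is longer than both adjacent balls and has at least $3/4$ of the length of its spacing.

Inserting $t_j$ multiplies the product of the lengths of the spacings by at most $d_j$. This partition therefore has $2(m+1)$ arcs and
$$\mathsf T\le\sum_{j\ge1}\log d_j-\sum_{j\ge0}\log r_j=A+n\log2.\tag{4.2}$$

**Each neck is counted twice.** Fix an integer $h\ge2$ and put $K=16H(4h+2)$. We claim that on side $i$,
$$\mathsf N_K\ge2(1-1/h)A_i-16(m+1).\tag{4.3}$$

Fix $r\in(0,1)$. Call a spacing *short* if its length is less than $4r$. Let $s(r)$ be the total length of the short spacings divided by $r$. Then $\int_0^1s(r)\,dr/r\le4(m+1)$.

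Divide the length circle into $\lceil1/r\rceil$ equal cells. By averaging over rotations, arrange that no $t_j$ is a grid point and that at most $2s(r)$ short spacings contain a grid point.

For each $j$ of side $i$ with $r_j\le r<d_j$, join the cell of $t_j$ to the cell of its recorded earlier point. Let $E_i(r)$ be the number of these edges, so that $\int_0^1E_i(r)\,dr/r=A_i$. Each such $t_j$ is the earliest point in its cell, so the edges form a rooted forest. Delete the edges whose depths lie in the least populated residue class modulo $h$. At least $(1-1/h)E_i(r)$ edges remain, and every component has graph diameter at most $2h$.

Consider a component with $c\ge2$ cells. Let $Z$ be the preimage on side $i$ of the points of $S_0$ in these cells, and let $D=\operatorname{diam}Z$. In each cell, take the last point of $S_0$ and the spacing following it. Each of these $c$ spacings contains a grid point. The set $Z$ lies in an arc of length $\min(1,2D)$, so at least $c-1$ of these spacings have preimages of length at most $2D$.

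Take one of the latter that is not short. On side $i$, let $B_k$ be the ball at its start and $B_{k+1}$ its gap. Then $\nu_i(B_k)\le2r\le\mu_k$. For $\rho\le2|B_k|$, (2.1) gives $\omega_K(e_k,\rho)\le2r$.

For $2|B_k|<\rho\le|B_k|+|B_{k+1}|$, we have $\rho\le4D$. Some $z\in Z$ has $d(e_k,z)\ge D/2$. It is joined to $e_k$ by at most $4h+2$ steps that are $r$-links on side $i$: one step to the centre of the ball, followed by steps within cells and along edges. By (4.1), $\omega_K(e_k,\rho)\le r$. Thus $W_k\le2r\le\mu_k$.

The same argument applies to the spacings preceding the first points of the cells, and it produces different junctions $e_k$. Therefore
$$\#\{k:W_k\le2r\le\mu_k\}\ge2(1-1/h)E_i(r)-4s(r).$$
Integrating against $dr/r$ proves (4.3).

**Conclusion.** Put $\sigma=(2-\theta)/2$ and take $h\ge2/\sigma$. Add (4.3) over the two sides, and use (T1) and (4.2). This gives
$$\sigma A\le2n\log2+C(m+1)\le2n\log2+C+\frac{CA}{\log M},$$
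with $C$ independent of $M$, $n$ and $t_0$. Choose $M$ and then $n_0$ large. Then $A\le4n/\sigma$ for $n\ge n_0$. ∎

We will use the elementary fact that, for $b\ge1$, the $b2^{-\ell}$-neighbourhood of $S_\ell$ has measure at most $b|F_\ell|$.

For an integer $\lambda\ge1$, call a point *$\lambda$-admissible* if, for some $0\le g\le n$, it belongs to $2^{-g-\lambda}\mathbb Z$ and is within $2^{\lambda-g}$ of $S_g$.

**Lemma 9.** *A partition of the length circle with $\lambda$-admissible endpoints has $\mathsf T\le C(\lambda)C_0n$.*

*Proof.* On the length circle,
$$\mathsf T=\int_0^1\#\{k:|B_k|<r\le|B_{k+1}|\}\,\frac{dr}r.$$
Let $2^{-s-1}<r\le2^{-s}$ and $g'=(s-\lambda)_+$. Each counted arc $B_k$ has an endpoint with $g\ge g'$. In particular, no arc is counted if $g'>n$. These endpoints are within $2^{\lambda-g'}$ of $S_{g'}$ and are $r$-separated. So there are at most $2^{2\lambda+2}\alpha_{g'}$ of them. Sum over $s$. ∎

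### 4.2 Test functions

For functions on $\mathbb T$, put
$$\mathcal J(dx\,dy)=\frac{dx\,dy}{|e^{2\pi ix}-e^{2\pi iy}|^2},\qquad \mathcal E(g)=\iint(g(x)-g(y))^2\,\mathcal J(dx\,dy).$$
The harmonic extension $Pg$ has Dirichlet integral $2\pi\mathcal E(g)$. If $g$ is continuous and of bounded variation, and $|dg|$ has finite logarithmic energy, Fourier series give
$$\mathcal E(g)=\frac1{2\pi^2}\iint\log\frac1{|e^{2\pi ix}-e^{2\pi iy}|}\,dg(x)\,dg(y).\tag{4.4}$$
The measure $\mathcal J$ is Möbius invariant. For disjoint arcs $E,G$,
$$\mathcal J(E\times G)\le\frac{\min(|E|,|G|)}{8\,d(E,G)}.\tag{4.5}$$

**Proposition 10.** *There are $C,n_1$ such that the following holds for all $t_0$ and $n\ge n_1$. There is a $C2^n$-Lipschitz function $g$ on the length circle, equal to $1$ within distance $2^{-n}$ of $t_0$, such that each $g\circ\phi_i$ has a continuous extension $U_i$ to $\overline{\mathbb D}$. The function $U_i$ is locally Lipschitz in $\mathbb D$, vanishes on $\{|z|\le1/2\}$, and satisfies $\int_{\mathbb D}|\nabla U_i|^2\le C/n$.*

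*Proof.* Put $N=20C_0$, $H_0=5N^2$ and $H=12H_0$, and apply Lemma 8. Let $L$ be an integer with $2^L\ge4(M+2)N$, to be fixed in Step 1. We take $n$ large in terms of all these constants.

At most $n/20$ levels have $\alpha_\ell>N$. So there is a $2L$-separated set $\mathcal G_0\subset[n/2,n-L-1]$ of $\lceil n/(6L)\rceil$ levels with $\alpha_\ell,\alpha_{\ell+L}\le N$. For $\ell\in\mathcal G_0$, use closed dyadic arcs of the length circle to define:

- $E_\ell$, the union of the arcs of generation $\ell+L$ that meet $F_{\ell+L}$;
- $O_\ell$, the union of the arcs of generation $\ell$ at distance at least $M2^{-\ell}$ from $S_\ell$;
- $\mathcal M_\ell$, the set of arcs of generation $\ell+L+1$ in the closure of $\mathbb T\setminus(E_\ell\cup O_\ell)$.

The sets $E_\ell$ and $O_\ell$ are disjoint. Each component of $E_\ell$ contains a component of $F_{\ell+L}$, and each component of $\mathbb T\setminus O_\ell$ contains one of $F_\ell$. So $E_\ell$ and $O_\ell$ have at most $N$ components each. Also $|E_\ell|\le2N2^{-\ell-L}$ and $\#\mathcal M_\ell\le C(L,M,N)$.

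For $J\in\mathcal M_\ell$, the arc $3J$ stays at least $2^{-\ell-L-1}$ from $S_{\ell+L}$. On the other hand, if $\ell<\ell'$ are in $\mathcal G_0$, then
$$(\mathbb T\setminus O_{\ell'})\cup\bigcup_{J\in\mathcal M_{\ell'}}3J\ \subset\ F_{\ell+L+2}.\tag{4.6}$$

**Step 1: separating the two zones.** Call $\ell$ *crowded* on side $i$ if the preimages $E,G$ of some components of $E_\ell,O_\ell$ satisfy
$$\rho_0:=d(E,G)\le H_0\min(|E|,|G|).$$
Let $[x_*,x_*+\rho_0]$ be a shortest arc between $E$ and $G$. By (2.1),
$$\omega_H(x_*,\rho_0)\le\nu_i(E)\le2N2^{-\ell-L}.$$

We claim that $\omega_H^+(x_*,\rho_0)\ge2^{-\ell}$. The subarc of $G$ of length $\rho_0/H_0$ adjacent to $[x_*,x_*+\rho_0]$ contains some $I\in\mathcal N_H(x_*,\rho_0)$. If the claim fails, there is $x'\in I$ such that $w(J)\le2^{-\ell}$ whenever $x'\in J\subset I$.

Choose $x\in E$ with $\phi_i(x)\in S_{\ell+L}\subset S_\ell$. Then $d(x,x')\le3H_0|E|$. Let $\rho\le d(x,x')$. Applying (2.1) to $E$ gives $\omega_H(x,\rho)\le2^{-\ell}$. If $\rho\ge\rho_0$, it also gives $\omega_H(x',\rho)\le2^{-\ell}$. If $\rho<\rho_0$, this last bound follows by using a dyadic subarc of $I$ containing $x'$. Thus $x$ and $x'$ are $2^{-\ell}$-linked. Since $\phi_i(x')\in O_\ell$, this contradicts Lemma 8(1) and proves the claim.

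Now cut the length circle, for every $\ell\in\mathcal G_0$, at the following points:

- the points of $2^{-\ell-L}\mathbb Z$ within $3\cdot2^{-\ell-L}$ of $S_{\ell+L}$;
- the points of $2^{-\ell}\mathbb Z$ within $(M+1)2^{-\ell}$ of $S_\ell$.

This partition has $m\le C_2n/L$, and Lemma 9 gives $\mathsf T\le C_2n$, where $C_2$ is independent of $L$. Each arc $[x_*,x_*+\rho_0]$ above is a union of at least two arcs of its pullback. So each level crowded on side $i$ contributes the interval $[2N2^{-\ell-L},2^{-\ell}]$ to $\mathsf R_H$ on that side. These intervals are disjoint. By (T2),
$$\#\{\text{crowded levels}\}\cdot\log\frac{2^L}{2N}\le2\varepsilon C_2n+\frac{2C_\varepsilon C_2n}L.$$
Choose $\varepsilon$ small and then $L$ large, so that at most $n/(24L)$ levels are crowded on either side. At every other level, (4.5) gives on both sides
$$\mathcal J(\phi_i^{-1}E_\ell\times\phi_i^{-1}O_\ell)\le\frac{N^2}{8H_0}=\frac1{40}.\tag{4.7}$$

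**Step 2: bounding potentials.** Call $\ell$ *rough* on side $i$ if $\mathcal I_{12}(\phi_i^{-1}(3J))>a$ for some $J\in\mathcal M_\ell$. Choose one such $J$ for each level rough on side $i$. By (4.6), the chosen arcs $3J$ are disjoint. Their endpoints are $(L+1)$-admissible.

Cut the circle at these endpoints. Lemma 9 and (T3) bound the number of rough levels by $Cn/\log a$. Fix $a$ so that at most $n/(24L)$ levels are rough on either side. Let $\mathcal G\subset\mathcal G_0$ consist of the levels that are neither crowded nor rough. Then $\#\mathcal G\ge n/(12L)$.

**Step 3: one function for each level.** Let $\ell\in\mathcal G$ and $J\in\mathcal M_\ell$. The points of $3J$ at which either potential $\mathcal U_{\phi_i^{-1}(3J)}\circ\phi_i^{-1}$ exceeds $a$ have measure at most $|J|/2$. Remove them. Let $\sigma_-$ and $\sigma_+$ be normalised Lebesgue measure on what remains of the left and right thirds of $3J$.

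Let $\chi_J$ vanish off $3J$ and satisfy $d\chi_J=\sigma_--\sigma_+$. It equals $1$ on $J$ and is $2/|J|$-Lipschitz. Since $d\chi_J$ has total mass zero, we may add $\log(2\pi|B|)$ to the kernel in (4.4), where $B=\phi_i^{-1}(3J)$. On $B\times B$, the new kernel lies between $0$ and $\log(e|B|/d(x,y))$. Hence $\mathcal E(\chi_J\circ\phi_i)\le Ca$ on both sides.

Put
$$\chi=\max_{J\in\mathcal M_\ell}\chi_J,\qquad g_\ell=(1-\chi)1_{E_\ell},\qquad g_\ell'=(1-\chi)1_{O_\ell}.$$
The function $g_\ell$ is $2^{n+1}$-Lipschitz and equals $1$ on $F_{\ell+L+1}$. Since $g_\ell+g_\ell'=1-\chi$ and $g_\ell g_\ell'=0$,
$$(g_\ell(s)-g_\ell(t))^2\le(\chi(s)-\chi(t))^2+2g_\ell(s)g_\ell'(t)+2g_\ell(t)g_\ell'(s).$$
The energy of a maximum is at most the sum of the energies. With (4.7), this gives $\mathcal E(g_\ell\circ\phi_i)\le C$.

**Step 4: averaging.** Let $\psi(s)=\min\{1,(3s-1)_+\}$, and define
$$g=\frac1{\#\mathcal G}\sum_{\ell\in\mathcal G}\psi(g_\ell),\qquad U_i=\frac1{\#\mathcal G}\sum_{\ell\in\mathcal G}\psi\big(P[g_\ell\circ\phi_i]\big).$$

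The gradients of the summands of $U_i$ have disjoint supports in $\mathbb D$. Indeed, suppose the harmonic extensions for $\ell<\ell'$ both lie in $[1/3,2/3]$ at $z$. We have $\{g_{\ell'}>0\}\subset E_{\ell'}$, and $\{g_\ell<1\}\subset O_{\ell'}$ by (4.6). So the preimages of $E_{\ell'}$ and $O_{\ell'}$ both have harmonic measure at least $1/3$ from $z$. Moving $z$ to $0$ shows that the $\mathcal J$-measure of their product is at least $1/36$. This contradicts (4.7).

Consequently $\int|\nabla U_i|^2\le C/\#\mathcal G\le C/n$.

Finally, $E_\ell$ consists of at most $N$ arcs of length at most $2N2^{-n/2}$. By uniform continuity of $\phi_i^{-1}$, all the harmonic extensions are less than $1/3$ on $\{|z|\le1/2\}$ once $n$ is large, uniformly in $t_0$. So $U_i$ vanishes there. ∎

## 5. Proof of Theorem 3

We approximate by circle domains, following Bishop [Bi], and use a length–area argument in the spirit of Schramm's transboundary extremal length [Sc].

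**Approximation.** For $k\ge2$, divide the length circle alternately into $k$ open arcs of length $k^{-2}$ and $k$ closed arcs of length $k^{-1}-k^{-2}$. Interpolate $\phi_2^{-1}\circ\phi_1$ piecewise linearly at the $\phi_1$-preimages of the division points. The resulting homeomorphism is bi-Lipschitz, so it has a welding by the classical theorem for quasisymmetric maps.

Remove the images of the $k$ closed arcs from the sphere. By Koebe's theorem, the remaining domain is conformally equivalent to the complement of $k$ disjoint closed round discs. Composing, we obtain conformal maps $f_1^k,f_2^k$ on $\mathbb D,\mathbb D^*$, continuous up to the boundary.

The sphere is the disjoint union of their two images, the $k$ discs, and $k$ arcs that we call *gates*. Discs correspond to the closed arcs of the length circle, and gates to the open arcs. The maps $\eta_i^k=f_i^k\circ\phi_i^{-1}$ both send each open arc onto its gate.

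Normalise so that $f_2^k(z)=z+O(1/z)$. By the standard distortion theorem, the complement of $f_2^k(\mathbb D^*)$ lies in $\{|w|\le2\}$, and $f_2^k(\{|z|>2\})\supset\{|w|>4\}$.

**Equicontinuity.** Fix $t_0$, $n\ge n_1$ and $i$. Let $Z=\eta_i^k([t_0-2^{-n},t_0+2^{-n}])$ and $D=\operatorname{diam}Z$, and pick $w_0\in Z$.

Take $g,U_1,U_2$ from Proposition 10. Reflect $U_2$ to $\mathbb D^*$, and transport both functions by $f_1^k,f_2^k$. This gives a function $U$ on the union of the two images. Its Dirichlet integral is at most $C/n$, and it vanishes on $\{|w|>4\}$.

Attach to each gate or disc the interval of values of $g$ on the closure of its length arc. All limiting values of $U$ at that gate or disc lie in this interval. A gate and a disc that touch have intersecting intervals.

Let $\Gamma$ be a straight line meeting $Z$. Every $s\in(0,1)$ is either a value of $U$ on $\Gamma$, or lies in the interval of a gate or disc meeting $\Gamma$. Otherwise the sign of $U-s$ would extend to a locally constant function on $\Gamma$, positive on $Z$ and negative far away. The open arcs have total length $1/k$, so
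$$1\le\int_\Gamma|\nabla U|+\frac{C2^n}k\big(1+\#\{\text{discs meeting }\Gamma\}\big).$$

Integrate this over the lines meeting $Z$, with respect to the motion-invariant measure on lines. We use three facts.

- The lines meeting $Z$ have measure between $2D$ and $\pi D$.
- The directions of the lines through $w$ that meet $Z$ have measure at most $C\min(1,D/|w-w_0|)$.
- The discs are disjoint and lie in $\{|w|\le2\}$, so their diameters sum to at most $4\sqrt k$.

By Cauchy–Schwarz,
$$D\le CD\sqrt{\frac{\log(16/D)}n}+\frac{C2^n}{\sqrt k}.$$
It follows that
$$D\le16e^{-cn}+C2^nk^{-1/2},\tag{5.1}$$
with constants $c,C>0$ independent of $t_0$, $n$ and $k$.

**The limit.** By (5.1) and the Arzelà–Ascoli theorem, both $\eta_i^k$ converge uniformly along a subsequence. The limits coincide because the gates are shared. Call the common limit $\eta$. It is Hölder continuous by (5.1).

By the maximum principle, $f_1^k$ and $f_2^k(z)-z$ converge uniformly on the closed discs. We obtain maps $f_1,f_2$ with $f_i\circ\phi_i^{-1}=\eta$. The normalisation makes $f_2$ univalent. By the reflection principle, $\eta$ is then not constant on any arc. So $f_1$ is nonconstant. By Hurwitz's theorem it is univalent, and the images $\Omega_1,\Omega_2$ are disjoint. Both have boundary $\eta(\mathbb T)$.

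It remains to show that $\eta$ is injective. Suppose $\eta(s)=\eta(t)=w$ with $s\ne t$. The image under $f_1$ of the chord from $\phi_1^{-1}(s)$ to $\phi_1^{-1}(t)$ is a Jordan curve $\Gamma\subset\Omega_1\cup\{w\}$. Since $\Omega_1$ is open, the two parts of $\mathbb D$ cut out by the chord map to different sides of $\Gamma$.

The connected set $\Omega_2$ lies on one side of $\Gamma$. Consider the boundary arc of the part of $\mathbb D$ that maps to the other side. Its image lies in the closures of both sides, and hence in $\Gamma\cap\partial\Omega_1=\{w\}$. So $\eta$ is constant on an arc, a contradiction.

Thus $\eta(\mathbb T)$ is a Jordan curve with complementary components $\Omega_1$ and $\Omega_2$, and $(f_1,f_2)$ is the required welding. ∎
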